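\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The measure of oscillatory motions]{Action-angle variables at infinity and the measure of oscillatory motions in the three-body problem}
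\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for any masses, the three-body problem has arbitrarily small smooth and rapidly decreasing perturbations whose oscillatory motions have positive Lebesgue measure. The Kolmogorov--Alekseev conjecture therefore fails in the smooth category. In the opposite direction, we prove the conjecture for the orbits with non-zero Lyapunov exponents of the unperturbed Sitnikov problem, for every eccentricity.
\end{abstract}
\maketitle

\section{Introduction}

The bounded orbits of an integrable Hamiltonian system wind around Liouville tori, and KAM theory shows that most of these tori survive a small perturbation. In celestial mechanics the family of tori reaches infinity. A change of variables due to McGehee \cite{McG} turns infinity into a hypersurface $Z$ along which the symplectic form has a pole. Kiesenhofer, Miranda and Scott \cite{KMS} asked which features of integrable dynamics persist under perturbation at such a hypersurface. They proved an action-angle theorem and a KAM theorem for tori inside $Z$, and Miranda and Planas \cite{MP} treated poles of higher order. These results do not describe the orbits which come arbitrarily close to $Z$ and keep returning from it.

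In the three-body problem these orbits are the \emph{oscillatory motions} of Chazy \cite{C}. In Alekseev's table of past and future final motions \cite{A}, they are the only entry not known to have either zero or positive Lebesgue measure. Alekseev states the conjecture, which he attributes to Kolmogorov, that their measure is zero. Arnold called this the central problem of celestial mechanics (see \cite{GK}).

Oscillatory motions were first constructed by Sitnikov \cite{S}, and Alekseev and Moser \cite{Mo} explained them by symbolic dynamics. Later existence results include \cite{GMS} for the circular restricted problem and \cite{GMPS} for the planar problem. Gorodetski and Kaloshin \cite{GK} proved that they have full Hausdorff dimension for many parameters in two restricted problems. All these orbits come from horseshoes, which give no information on Lebesgue measure. Pustyl'nikov \cite{Pu} found unbounded orbits of positive measure for a bouncing ball, but they drift to infinite energy, which conservation of energy rules out here.

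This article contains two results on the measure of oscillatory motions. The first is Theorem~\ref{thm:main}: \emph{for any three masses, in the plane and in space, the rotation invariant Schwartz functions $W$ such that the oscillatory motions of $H+W$ have positive measure are dense in the Schwartz topology.} Here $H$ is the Newtonian Hamiltonian. The perturbed system keeps all the classical first integrals and agrees with $H$ to infinite order along $Z$. Hence the conjecture cannot be proved by an argument which is stable under such perturbations.

The second result, Theorem~\ref{thm:sit}, concerns Newtonian gravity itself: \emph{in the Sitnikov problem with any eccentricity, the oscillatory motions along which the return map has a non-zero Lyapunov exponent have measure zero.} We do not decide the conjecture for $W=0$. In the Sitnikov problem, what remains open is the case of zero exponents.

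To prove the first result we make the near-parabolic dynamics integrable by a small perturbation and then perturb again, as Douady \cite{D} does near an elliptic point. The resulting model is a version of the Kepler map \cite{Pe}. We build in it a nested sequence of towers, in the spirit of Anosov and Katok \cite{AK}. Each tower fills most of the previous one and makes a longer excursion towards $Z$. The first tower uses the idea that compositions of H\'enon-like maps have arbitrary jets, which comes from \cite{T,GTS} and also underlies \cite{BT}. The second result combines the spiralling near $Z$ found by Alekseev and Moser with the principle, going back to \cite{BR}, that a hyperbolic set of positive measure contains whole invariant curves.

{\bf Organization of this paper:} Section 2 fixes notation and collects standard facts on symplectic maps. Section 3 contains the construction for twist maps. In Section 4 we obtain action-angle variables at infinity for the three-body problem, and in Section 5 we deduce the first result. Section 6, which is independent of the others, treats the Sitnikov problem.

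\section{Preliminaries}

\subsection{The three-body problem and its singular set}

Fix masses $m_0,m_1,m_2>0$ and $d\in\{2,3\}$. We regard $\R^2$ as the horizontal plane of $\R^3$. In Jacobi coordinates, $\xi=(q_1,p_1)\in\R^{2d}$ describes the binary $m_0,m_1$ and $(q,p)\in\R^{2d}$ describes the third body. The Hamiltonian is $H=H_1+H_2+H_3$, where
\begin{gather*}
H_1=\frac{|p_1|^2}{2\mu_1}-\frac{m_0m_1}{|q_1|},\qquad H_2=\frac{|p|^2}{2\mu_2}-\frac{\kappa}{|q|},\\
H_3=\frac{\kappa}{|q|}-\frac{m_0m_2}{|q+\mu_1q_1/m_0|}-\frac{m_1m_2}{|q-\mu_1q_1/m_1|},
\end{gather*}
with $\mu_1=m_0m_1/(m_0+m_1)$, $\kappa=(m_0+m_1)m_2$ and $\mu_2=\kappa/(m_0+m_1+m_2)$.

\begin{definition}
A solution is {\bf oscillatory} if it is defined for all time and $|q_1|+|q|$ has infinite upper limit and finite lower limit, both as $t\to+\infty$ and as $t\to-\infty$. We denote by $\cS$ the space of $SO(d)$-invariant Schwartz functions on $\R^{4d}$, with the Schwartz topology.
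\end{definition}

Put $u=1/|q|$, $\n=q/|q|$, $\nu=p\cdot\n$ and $G=q\times p$, so that $p=\nu\n+u\,G\times\n$. The symplectic form is the sum of $u^{-2}du\wedge d\nu$ and the canonical forms in $(\n,G)\in T^*S^{d-1}$ and in $\xi$. It is a $b^2$-symplectic form with singular set $Z=\{u=0\}$. The substitution $u=x^2/2$ turns it into a $b^3$-form as in \cite{KMS}. Where $\xi$ and $p$ are bounded, a function is Schwartz exactly when it is smooth in $(u,\n,p,\xi)$ and {\bf flat}, that is, vanishes to infinite order on $Z$. The Schwartz topology is then the $C^\infty$ topology in these variables.

Let $\cB$ be the set of $\xi$ whose Kepler ellipse has semi-major axis in $(1/2,2)$ and eccentricity less than $1/2$. On $\cB$ we have $H_1=H_1(L)$, where $H_1'>0$ and the Delaunay action $L$ generates a free $2\pi$-periodic flow. We write $\langle\,\cdot\,\rangle$ for the average along this flow, and $L_*$ for the value of $L$ at semi-major axis $1$. Expanding in $u$,
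\begin{equation}\label{eq:quad}
H_3=-\tfrac12m_2\mu_1\big(3(\n\cdot q_1)^2-|q_1|^2\big)u^3+O(u^4).
\end{equation}

\subsection{Basics on perturbations of symplectic maps}

We use the convention $\dot x=\partial_yw$, $\dot y=-\partial_xw$. Maps may depend smoothly on parameters, and $C^r$ norms always include derivatives in the parameters. We need three standard facts.

\smallskip\noindent{\bf (P1)} A symplectic embedding $g$ of a box which is close to the identity has a generating function $x\cdot y'+\gamma(x,y')$ with $\gamma$ small. Multiplying $\gamma$ by a cut-off gives a compactly supported symplectic map, close to the identity, which equals $g$ on a given smaller box. Multiplying $\gamma$ by a function of time shows that $g$ is generated by a small time-dependent Hamiltonian. This Hamiltonian has compact support if $g$ has, and it is $O(|z|^{M+1})$ if $g(z)=z+O(|z|^M)$. Smallness in $C^{r+1}$ gives smallness in $C^r$.

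\smallskip\noindent{\bf (P2)} Let $(\theta,A)$ be angle-action pairs and let $S_A$ be a family of symplectic embeddings of a ball. Then $S_A$ has a symplectic lift
\[
(\theta,A,z)\mapsto(\theta+\psi(A,z),A,S_A(z)),
\]
and $\psi$ is unique up to a function of $A$. Indeed, if $\vartheta$ is the Liouville form in $z$, then $S^*\vartheta-\vartheta=d\gamma+\psi\cdot dA$ for some $\gamma(A,z)$ and $\psi(A,z)$. A lift of the identity satisfies $d\psi\wedge dA=0$, so $\partial_z\psi=0$.

\smallskip\noindent{\bf (P3)} Let $(\tau,h,X)$ be canonical coordinates on a flow box of the Hamiltonian $h$, and let $w(\tau,h,X)$ be $C^r$-small, with support in a fixed compact subset of the box. Define $h'$ implicitly by $h'=h+w(\tau,h',X)$. Then $h'-h$ is $C^r$-small, has compact support and has the symmetries of $w$. The level $\{h'=c\}$ equals $\{h+w(\tau,c,X)=c\}$. Hence on this level, crossing the box acts on $X$ by the flow of the time-dependent Hamiltonian $w(\tau,c,X)$.

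\section{Twist maps with a singular frequency}

Let $\T=\R/\Z$, let $\Lambda$ be a closed ball of parameters and let $y_*>0$.

\begin{definition}
A {\bf singular twist map} is a smooth family of maps $T(x,y)=(x+P(y,\lambda),y)$ of $\T\times(0,y_*)$, $\lambda\in\Lambda$, such that for some $\gamma>0$ and some smooth $c>0$
\begin{equation}\label{eq:twist}
\eta^{\gamma}P(\eta y,\lambda)\to c(\lambda)y^{-\gamma}\qquad\text{as }\eta\to0^+,
\end{equation}
with all derivatives, locally uniformly on $(0,\infty)\times\Lambda$. An {\bf admissible map} is a smooth family $g$ of area-preserving diffeomorphisms of $\T\times\R$ supported in a compact subset of the rectangle $(\T\setminus\{1/2\})\times(-y_*,y_*)$. We write $\|g\|_r=\|g-\id\|_{C^r}$.
\end{definition}

\begin{theorem}\label{thm:twist}
Let $T$ be a singular twist map, $r\ge1$ and $\eps>0$. There are an admissible map $g$ with $\|g\|_r<\eps$ and a compact set $\Omega\subset\T\times(0,y_*)\times\Lambda$, each slice $\Omega_\lambda$ of which has positive area, with the following property. The orbit $(x_j,y_j)$ under $g\circ T$ of any point of $\Omega_\lambda$ is defined for all $j\in\Z$, and
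\[
\liminf_{j\to+\infty}y_j=\liminf_{j\to-\infty}y_j=0.
\]
\end{theorem}

After rescaling $y$ we may assume $y_*=3$. Fix a cut-off $\zeta(y)$ supported in $(-3,3)$ and equal to $1$ on $[-2,2]$. By \eqref{eq:twist} and the implicit function theorem, for large $k\in\R$ the equation $P(y,\lambda)=k$ has a solution $y=\eta[k](\lambda)$ such that $k^{1/\gamma}\eta[k]\to c^{1/\gamma}$ in $C^\infty(\Lambda)$. In particular $\eta[k]\to0$ with all derivatives. We say that a map is supported \emph{over} an interval $K$ if it is supported in $K\times\R$.

\subsection{A periodic rectangle}

For odd $m$, let $\Delta_i\subset\T$ be the open interval of radius $1/(4m)$ about $i/m$. These intervals stay away from $1/2$.

\begin{lemma}\label{lem:per}
Given $r$, there are an odd $m$ and $0<c_0<1/(4m)$ with the following property. Let $I\subset\tilde I\subset[-c_0,c_0]$ be a compact and an open interval, and let $\eps>0$. For all large $k\in\Z+1/m$ there are $a>0$ and an admissible map $B$, supported over $\tilde I\cup\Delta_1\cup\dots\cup\Delta_{m-1}$, such that $\|B\|_r<\eps$ and every $w\in I\times[\eta[k]-a,\eta[k]+a]$ satisfies
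\[
(BT)^mw=w,\qquad (BT)^iw\in\Delta_i\times(0,1)\quad(0<i<m).
\]
\end{lemma}

\begin{proof}
Fix an integer $M>r(1+1/\gamma)$ and an odd $m\ge M+2$. Write $\eta=\eta[k]$ and
\[
p(Y)=k^{-1}P(\eta(1+Y),\lambda)-1 .
\]
Then $p(0)=0$, and $p\to(1+Y)^{-\gamma}-1$ in $C^\infty$ near $Y=0$ as $k\to\infty$.

We first solve a formal problem. Let $\Theta_i$ be the map $(X,Y)\mapsto(X+p(Y),Y)$ followed by $(X,Y)\mapsto(X,Y+b_i(X))$. We look for polynomials $b_1,\dots,b_m$ of degree at most $M$, vanishing at $0$, such that $\Gamma=\Theta_m\circ\dots\circ\Theta_1$ has the $M$-jet of the identity at the origin.

Give all the $b_i$ the slope $\beta$ defined by $2+\beta p'(0)=2\cos(2\pi/m)$. The common linear part $A$ of the $\Theta_i$ is then conjugate to a rotation by $2\pi/m$. Thus $A^m=\id$, and since $m$ is odd no two of the linear forms $l_i=X\circ A^i$, $1\le i\le m$, are proportional. Suppose that $\Gamma-\id$ begins in degree $s$, with $2\le s\le M$. As $\Gamma$ preserves area, its term of degree $s$ is the Hamiltonian vector field of a homogeneous polynomial of degree $s+1$. Adding $-(s+1)c_iX^s$ to $b_i$ adds $\sum c_il_i^{s+1}$ to this polynomial and leaves the lower terms unchanged. By Vandermonde's determinant, $l_1^{s+1},\dots,l_{s+2}^{s+1}$ form a basis of the homogeneous polynomials of degree $s+1$, so the term can be removed. The resulting coefficients of the $b_i$ are smooth functions of the $M$-jet of $p$. They are therefore bounded in $C^\infty(\Lambda)$ as $k\to\infty$.

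Near $(i/m,\eta)$ use the coordinates $(\bar x,\bar y)$ given by $x=i/m+\bar x$ and $y=\eta(1+\bar y/k)$. From the $i$-th chart to the next, $T$ reads $(\bar x,\bar y)\mapsto(\bar x+kp(\bar y/k),\bar y)$. In the $i$-th chart consider the shear $\bar y\mapsto\bar y+kb_i(\bar x/k)$. The composition of $T$ with this shear tends to $A$. So for $c_0$ small and $k$ large, the first $m$ iterates of $[-c_0,c_0]^2$ remain in $|\bar x|<1/(8m)$.

In the original coordinates the shear is $y\mapsto y+\eta b_i(\bar x/k)$, which tends to the identity in $C^\infty$. Cut off its Hamiltonian by $\zeta(y)$ and by a function of $x$. For $i<m$ take this function supported in $\Delta_i$ and equal to $1$ for $|\bar x|\le1/(8m)$. For $i=m$ take it supported in $\tilde I$ and equal to $1$ near $I$. This gives an admissible map $B_0$ with $\|B_0\|_r\to0$.

On $I\times[-c_0,c_0]$ the map $(B_0T)^m$ reads $k\Gamma(\bar x/k,\bar y/k)$. The latter map is $O(k^{-M})$-close to the identity, with all derivatives, on bounded sets. By (P1) there is an area-preserving map $B_1$, equally close to the identity and supported in $\tilde I\times(-2c_0,2c_0)$, which inverts it on that rectangle. In the coordinates $(x,y,\lambda)$ each derivative costs a factor $O(k/\eta)=O(k^{1+1/\gamma})$. By the choice of $M$ we get $\|B_1\|_r\to0$. Take $B=B_1B_0$ and $a=c_0\min\eta/k$.
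\end{proof}

\subsection{Slow passage through a rectangle}

The next lemma makes a very thin rectangle sweep out most of a given one. It also undoes a prescribed shear $s$, however strong. It is essential that $\beta$ does not depend on $s$.

\begin{lemma}\label{lem:slow}
Let $I=[b,b+\ell]$ lie in the interior of an interval $K\subset(-1/2,1/2)$, and let $r\ge1$ and $0<\eps<1$. There is $\beta>0$, with $[b-\beta,b+\ell+\beta]\subset K$, such that the following holds.

Let $K'\subset(b+\ell,b+\ell+\beta)$ be a compact interval, let $0<a\le1$, and let $s(y,\lambda)$ be smooth near $y=0$ with $s(0,\lambda)=0$. Then there are an arbitrarily small $a'>0$, an integer $N$ and an admissible map $V$ supported over $K$ such that
\begin{equation}\label{eq:area}
\|V\|_r<\eps,\qquad (N-1)\beta a'\ge(1-\eps)\ell a,
\end{equation}
and every $w=(x,y)\in K'\times[-a',a']$ satisfies
\begin{equation}\label{eq:pass}
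\begin{gathered}
V^{-j}w\in I\times[-a,a]\quad(1\le j\le N),\\
V^{-N-1}w=(x-\ell-\beta+s(y),y)\in K\times[-a,a].
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Translate so that $b=0$, and put $\delta=\eps/10$. Let $\psi_0$ be a cut-off supported in $K$ and equal to $1$ near $I$. Let $\psi_1$ be a cut-off supported in $(0,\ell)$ and equal to $1$ on $[\delta\ell,(1-\delta)\ell]$. Both take values in $[0,1]$. For $0<\alpha<1$ put
\[
v=\beta\big(\psi_0-(1-\alpha)\psi_1\big),
\]
and let $\phi$ be the time-one map of $v(x)y\zeta(y)$. Fix $\beta$ so small that $\psi_0=1$ on $[-\beta,\ell+\beta]$ and $\|\phi\|_r<\eps/2$ for all $\alpha$. On $|y|\le2$ the flow satisfies $\dot x=v(x)$ and preserves $v(x)y$.

The crossing time $N=\int_0^\ell dx/v$ is continuous in $\alpha$ and at least $(1-2\delta)\ell/(\alpha\beta)$. We let $\alpha\to0$ along values for which $N$ is an integer, and put $a'=(1-\delta)\alpha a$. The second inequality in \eqref{eq:area} then holds for small $\alpha$. If $-\beta<x<0$ and $|y|\le a'$, then
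\begin{gather*}
\phi^j(x,y)\in I\times[-(1-\delta)a,(1-\delta)a]\quad(1\le j\le N),\\
\phi^{N+1}(x,y)=(x+\ell+\beta,y).
\end{gather*}
On $[0.2\ell,0.8\ell]\times[-2,2]$ the map $\phi$ is the translation $R$ by $(\alpha\beta,0)$. Let $x\in K'-\ell-\beta$. For small $\alpha$ we also have $x+s(y)\in(-\beta,0)$, and while the orbit is in this middle region
\begin{equation}\label{eq:lag}
\phi^j(x+s(y),y)=\phi^j(x,y)+(\alpha s(y),0),
\end{equation}
both points being at height $y/\alpha$.

Let $\Theta$ be the time-one map, on $\R^2$, of $\psi_2(x)A(y)$. Here $\psi_2=0$ for $x\le0.4\ell$, $\psi_2=1$ for $x\ge0.6\ell$, and
\[
A(y)=-\zeta(2y)\int_0^{\alpha y}s .
\]
As $\alpha\to0$, $\Theta$ tends to the identity in $C^\infty$. It equals the identity for $x\le0.4\ell$ and for $|y|\ge3/2$. It equals the shear $(x+A'(y),y)$, which commutes with $R$, for $x\ge0.7\ell$. Hence $C=\Theta R\Theta^{-1}R^{-1}$ is supported in $(0.3\ell,0.72\ell)\times(-2,2)$ and tends to the identity.

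Put $V=C\phi$. On the middle region $V=\Theta R\Theta^{-1}$. So the $V$-orbit of $(x+s(y),y)$ is $\Theta\phi^j(x+s(y),y)$ until it passes $0.75\ell$. At that moment it coincides with $\phi^j(x,y)$, by \eqref{eq:lag} and because $A'(y/\alpha)=-\alpha s(y)$. From then on it follows $\phi^j(x,y)$. For small $\alpha$ the map $\Theta$ moves points by less than $\delta a$, and \eqref{eq:pass} follows.
\end{proof}

\subsection{The proof of Theorem \ref{thm:twist}}

Let $\eps_n=2^{-n}\eps_0$, with $\eps_0<1$ small compared with $\eps$. The chain rule gives $\|V\circ F-F\|_{C^k}\le C_k\|V\|_k(1+\|F\|_k)^k$. Hence, if admissible maps $V_n$ have a common compact support and $\|V_n\|_{r+n}<\eps_n$, the infinite composition $\cdots V_1V_0$ converges in $C^\infty$ to an admissible map which is $O(\eps_0)$-close to the identity in $C^r$.

\step{Step 1 -- the intervals.}
Take $m$ and $c_0$ from Lemma~\ref{lem:per}. Let $K_0=[-c_0,c_0]$ and let $I_0$ be a compact interval in its interior. Given $I_n=[b_n,b_n+\ell_n]$ and $K_n$, take $\beta_n$ from Lemma~\ref{lem:slow}, applied with $r+n$ and $\eps_n$. Choose compact intervals with
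\[
I_{n+1}\subset\operatorname{int}K_{n+1},\quad K_{n+1}\subset(b_n+\ell_n,b_n+\ell_n+\beta_n),\quad \ell_{n+1}\ge(1-\eps_n)\beta_n .
\]
Put $t_0=0$ and $t_{n+1}=t_n-\ell_n-\beta_n$. Both $K_{n+1}$ and $K_{n+1}-\ell_n-\beta_n$ are compact subsets of $K_n\setminus I_n$. Let $\tilde I_n\subset K_n$ be an open interval containing $I_n$ and disjoint from both. Then the intervals $\tilde I_n$ are pairwise disjoint, the intervals $\tilde I_n+t_n$ are pairwise disjoint, and all of them lie in $K_0$.

\step{Step 2 -- the excursions.}
Let $\chi_n(x)$ be supported in $\tilde I_n$ and equal to $x$ near $I_n$. Put $\eta_n=\eta[k_n]$, where $k_0\in\Z+1/m$ and $k_n\in\Z+t_n$ for $n\ge1$. Let $D_n$ be the time-one map of $-\eta_n\chi_n(x)\zeta(y)$. Near $I_n\times[-1,1]$ it adds $\eta_n$ to $y$. Let $U_n$ be $D_n^{-1}$ conjugated by the translation by $t_n$, so that it is supported over $\tilde I_n+t_n$.

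Take $k_n\to\infty$ so large that $\eta_n<1/2$ and $\|D_n\|_{r+n},\|U_n\|_{r+n}<\eps_n$. Take $k_0$ so large that Lemma~\ref{lem:per}, applied to $I_0\subset\tilde I_0$, also gives $a_0$ and $B$ with $\|B\|_r<\eps_0$. Define
\[
T_n(x,y)=(x+t_n+s_n(y),y),
\]
where $s_0=0$ and $s_n(y)=P(\eta_n+y,\lambda)-k_n$ for $n\ge1$. For $n\ge1$ we have $U_nTD_n=T_n$ near $I_n\times\{0\}$.

\step{Step 3 -- the map $g$.}
Given $a_n$, apply Lemma~\ref{lem:slow} with $K'=K_{n+1}$, $a=a_n$ and $s=s_{n+1}-s_n$. We obtain $V_n$, $N_n$ and $a_{n+1}=a'$. Put $Q_n=I_n\times[-a_n,a_n]$. We take $a_{n+1}<\frac12\min\eta_{n+1}$, and so small that $TD_{n+1}(Q_{n+1})$ lies over $\tilde I_{n+1}+t_{n+1}$ and $U_{n+1}TD_{n+1}=T_{n+1}$ on $Q_{n+1}$.

Let $D$ and $U$ be the compositions of all the $D_n$ and of all the $U_n$. Let $V_{\ge n}=\cdots V_{n+1}V_n$, which is supported over $K_n$, and put
\[
V=V_{\ge0},\qquad g=DVUB .
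\]
Then $g$ is admissible and $\|g\|_r<\eps$. We study the conjugate map $F=D^{-1}(gT)D=VUBTD$. Write $w\leadsto w'$ if $w'=F^jw$ for some $j\ge0$, all intermediate iterates being defined. Then
\begin{equation}\label{eq:one}
w\leadsto V(T_nw)\qquad(w\in Q_n).
\end{equation}
For $n\ge1$ this takes one step, since $B$ is the identity over $\tilde I_n+t_n$. For $n=0$ it takes $m$ steps, by Lemma~\ref{lem:per} and because $D$, $U$, $V$ are the identity over $\Delta_1,\dots,\Delta_{m-1}$.

\step{Step 4 -- the towers.}
We claim that
\begin{equation}\label{eq:two}
V(T_nw)\leadsto V_{\ge n}w\qquad(w\in K_n\times[-a_n,a_n]).
\end{equation}
This is trivial for $n=0$. Assume it for $n$. Let $w\in K_{n+1}\times[-a_{n+1},a_{n+1}]$, and write $N=N_n$ and $w_j=V_n^{-j}w$. By \eqref{eq:pass}, $T_{n+1}w=T_nw_{N+1}$. The points $w_1,\dots,w_N$ lie in $Q_n$, where $V_{\ge n+1}$ is the identity. So \eqref{eq:two}, applied to $w_{N+1}$, gives $V(T_{n+1}w)\leadsto w_N$. For $1\le j\le N$, \eqref{eq:one} and \eqref{eq:two} give $w_j\leadsto V_{\ge n}w_j=V_{\ge n+1}w_{j-1}$. Therefore
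\begin{equation}\label{eq:chain}
V(T_{n+1}w)\leadsto w_N\leadsto w_{N-1}\leadsto\dots\leadsto w_1\leadsto V_{\ge n+1}w,
\end{equation}
which proves the claim.

\step{Step 5 -- the oscillating set.}
Let $\Omega_n$ be the set of $w^0\in Q_0$ for which there are $w^i\in Q_i$, $1\le i\le n$, with
\[
w^i=V_i^{-j_i}w^{i+1},\qquad 2\le j_i\le N_i\qquad(0\le i<n).
\]
The sets $V_i^{-j}Q_{i+1}$, $1\le j\le N_i$, lie in $Q_i$. They miss $Q_{i+1}$, so they are pairwise disjoint and the $w^i$ are determined by $w^0$. The $\Omega_n$ are nested and compact, also jointly in $\lambda$. By \eqref{eq:area} and Step~1 their areas satisfy
\[
|\Omega_n|=|Q_n|\prod_{i<n}(N_i-1)\ge|Q_0|\prod_{i\ge0}(1-\eps_i)^2>0 .
\]
Hence $\Omega_\infty=\bigcap\Omega_n$ has positive area.

Let $w^0\in\Omega_\infty$. Since $j_n\ge2$, we have $V_{\ge n}w^n=V_nw^n\in Q_n$. By \eqref{eq:one} and \eqref{eq:chain},
\[
\dots\leadsto w^2\leadsto w^1\leadsto w^0\leadsto V_0w^0\leadsto V_1w^1\leadsto V_2w^2\leadsto\cdots .
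\]
Thus both half-orbits of $w^0$ meet each of the disjoint rectangles $Q_n$. On $D(Q_n)$ we have $0<y<2\eta_n$. The theorem holds with $\Omega_\lambda=D(\Omega_\infty)$. \qed

\section{Action-angle variables at infinity}

\subsection{Averaging over the binary}

\begin{lemma}\label{lem:av}
Shrink $\cB$ slightly. On $\{\xi\in\cB,\ |p|<1,\ u\text{ small}\}$ there is an $O(d)$-equivariant symplectic embedding $\Phi$, smooth up to $Z$ and equal to the identity on $Z$, such that $H\circ\Phi-\bar H$ is flat, where
\[
\bar H=H_1(L)+E,\qquad E=H_2+u^3F(u,\n,p,\xi).
\]
The function $F$ is smooth and invariant under $O(d)$ and under the flow of $L$. Its restriction to $Z$ is $F_0=-\frac12m_2\mu_1\langle3(\n\cdot q_1)^2-|q_1|^2\rangle$.
\end{lemma}

\begin{proof}
Let $\cA_k$ be the space of smooth $O(d)$-invariant functions of $(u,\n,p,\xi)$ divisible by $u^k$. A derivative in $q$ gains a factor $u$. Hence $\{\cA_j,\cA_k\}\subset\cA_{j+k}$ and $\{H_2,\cA_k\}\subset\cA_{k+1}$. The Hamiltonian vector field of $\chi\in\cA_3$ is smooth and vanishes on $Z$. Let $\Phi_\chi$ be its time-one map. By the Lie series, adding $\chi_k\in\cA_k$ to $\chi$ changes $H\circ\Phi_\chi$ by $\{H_1,\chi_k\}$ modulo $\cA_{k+1}$. Integration along the flow of $L$ shows that every element of $\cA_k$ with zero average is of the form $\{H_1,\chi_k\}$.

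We can therefore choose $\chi_3,\chi_4,\dots$ in turn so as to remove the part with zero average at each order. By Borel's lemma and averaging over $O(d)$ there is $\chi\in\cA_3$ with expansion $\sum\chi_k$. Take $\Phi=\Phi_\chi$ and $\bar H=\langle H\circ\Phi\rangle$. The value of $F_0$ comes from \eqref{eq:quad}.
\end{proof}

\subsection{The return map of near-parabolic orbits}

Let $M_0$ be the set where the total angular momentum is $Je_3$ with $J>0$, $e_3$ being the vertical unit vector. It is a symplectic submanifold, invariant under the flow of every $SO(d)$-invariant Hamiltonian, and it is open if $d=2$. A compactly supported smooth function on $M_0$ which commutes with $J$ extends to a compactly supported $SO(d)$-invariant one. In the region considered below, $A=(L,J)$ generates a free action of a $2$-torus on $M_0$ which preserves $\bar H$.

\begin{lemma}\label{lem:ret}
For every large $j$ there is an orbit $\cO$ of this torus in $\{E=0,\ L=L_*,\ J=j\}$ with the following properties. Around $\cO$ there are canonical coordinates $(\tau,h,\theta,A,z)$ on $M_0$, with $h=\bar H$ and $z\in\R^{2d-2}$. We write $a=(h,A)$, and $\cO=\{\tau=0,\ a=a_0,\ z=0\}$.
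\begin{enumerate}
\item The points of $\Sigma=\{\tau=0\}$ near $\cO$ with $E<0$ return to $\Sigma$. On the way $u$, $p$ and the eccentricity of $\xi$ are small for large $j$. The minimum $u_0$ of $u$ equals $-E$ times a positive smooth function of $(a,z)$.
\item The return map is
\[
\cP(\theta,a,z)=\big(\theta+\psi(a,z)+(H_1'(L)\cT,0),\ a,\ S_a(z)\big),
\]
where $\cT$ is the return time, $\psi$ and $S$ are smooth, and $S_a$ is symplectic. Moreover $S_{a_0}(0)=0$, and $DS_{a_0}(0)$ is symplectically conjugate to a product of non-trivial plane rotations.
\item Up to a smooth function of $(a,z)$,
\[
\cT=\int_\R\frac{\varphi(s,a,z)\,ds}{(u_0+s^2)^2},
\]
where $\varphi$ is smooth, compactly supported in $s$ and positive at $s=0$.
\end{enumerate}
Here ``smooth'' means smooth on a full neighbourhood of $(a_0,0)$, across $E=0$.
\end{lemma}

\begin{proof}
\emph{Step 1 -- continuation through $Z$.}
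Extend $F$ smoothly to $u<0$, and average the extension so that it keeps its symmetries. The function
\begin{equation}\label{eq:E}
E=\frac{\nu^2}{2\mu_2}-\kappa u+\frac{u^2|G|^2}{2\mu_2}+u^3F
\end{equation}
depends on $(\n,G,\xi)$ only through terms divisible by $u^2$. Hence the vector field $Y=u^{-2}X_E$ is smooth across $Z$. It preserves $E$, $L$ and the total angular momentum, it commutes with the symmetries, and
\begin{equation}\label{eq:XH}
X_{\bar H}=H_1'(L)X_L+u^2Y .
\end{equation}
On a level set of $E$ we have $\partial_uE\,du\wedge d\nu=O(u^2)$, and $\partial_uE=-\kappa$ on $Z$. So the symplectic form restricts to a smooth closed form on the level set, with $Y$ in its kernel. The return maps of $Y$ preserve this form, even when the orbits cross $Z$.

\step{Step 2 -- large angular momentum.}
Put $u=\hat u/j^2$, $\nu=\hat\nu/j$ and $G=j\hat G$. The vector field $Y/j$ becomes
\[
\hat u'=-\frac{\hat\nu}{\mu_2},\quad \hat\nu'=\frac{|\hat G|^2\hat u}{\mu_2}-\kappa,\quad \n'=\frac{\hat G\times\n}{\mu_2},\quad \hat G'=0,\quad \xi'=j^{-3}\hat u\,X_{F_0(\n,\cdot)},
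\]
up to errors which are $O(j^{-4})$ with all derivatives. For $j=\infty$ all orbits are periodic: $\n$ rotates uniformly about $\hat G$, and $(\hat u,\hat\nu)$ is a harmonic oscillator with the same frequency.

On $\{J=j,\ E=0\}$ we have $\hat G=e_3+O(1/j)$ and
\begin{equation}\label{eq:par}
\hat u=\mu_2\kappa(1+\cos f)+O(1/j),
\end{equation}
where $f$ is the angle through which $\n$ has turned since the pericentre. The return map of $Y$ to the pericentre section $\{\nu=0,\ \hat u\approx2\mu_2\kappa\}$ therefore moves $(\hat u,\n,\hat G)$ by $O(j^{-4})$ and sends
\begin{equation}\label{eq:sec}
\xi\mapsto\xi+j^{-3}X_{\mathcal Q}(\xi)+O(j^{-4}).
\end{equation}
Here $\mathcal Q$ is a positive multiple of $\int_0^{2\pi}(1+\cos f)F_0\,df$, with $\n$ running over the horizontal unit circle. Since $F_0$ is even in $\n$, the term with $\cos f$ drops out. So $\mathcal Q$ is a non-zero multiple of $\langle|q_1|^2-3(q_1\cdot e_3)^2\rangle$. For an ellipse of semi-major axis $1$, eccentricity $e$ and inclination $i$, this average is
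\begin{equation}\label{eq:hess}
1+\tfrac32e^2-\tfrac32i^2+O(e^4+i^4).
\end{equation}

\step{Step 3 -- an elliptic fixed point.}
Consider the quotient by the torus of the part of the pericentre section where $E=0$, $L=L_*$, $J=j$. Normalize the azimuth of $\n$ to be zero. Then $\xi$ determines $G$, $\n$ and $u$, so the quotient is identified with an open set of oriented ellipses of semi-major axis $1$. Restoring the azimuth after a return takes a rotation by $O(j^{-4})$. Hence the reduced return map is still given by \eqref{eq:sec}.

By \eqref{eq:hess}, the positively oriented horizontal circle is a non-degenerate zero of $X_{\mathcal Q}$. By the implicit function theorem the reduced map has a unique fixed point near it, at distance $O(1/j)$. Let $\cO$ be the corresponding torus orbit.

If $d=3$, reflection in the horizontal plane preserves $M_0$ and commutes with the reduced map, so it fixes this point. Its two eigenspaces are the eccentricity plane and the inclination plane. They are symplectic, symplectically orthogonal and invariant under the linearized map. If $d=2$ there is only the first plane. On each plane the Hessian in \eqref{eq:hess} is definite. So on each plane the linearized map is $\id+j^{-3}(N+o(1))$, where $N$ has non-zero imaginary eigenvalues. It preserves area and has non-real eigenvalues, hence it is conjugate to a non-trivial rotation.

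\step{Step 4 -- coordinates and return time.}
The functions $\bar H$, $L$, $J$ commute and are independent at $\cO$. The Darboux--Carath\'eodory theorem completes them to canonical coordinates near a point of $\cO$, and the torus action extends these coordinates along $\cO$. The section $\Sigma$ is invariant under the torus and transverse to $Y$. The return map of $Y$ to $\Sigma$ is thus smooth, equivariant, and conjugate to the one studied above. Together with \eqref{eq:XH} this gives (2), as long as $u$ stays positive.

By \eqref{eq:par}, $u$ has a single minimum $u_0(a,z)$ along each $Y$-orbit from $\Sigma$ to $\Sigma$. This minimum is non-degenerate and $\hat u$ is small there. At the minimum $\partial_\nu E=0$, so $\nu=O(u_0^3)$. Then \eqref{eq:E} shows that $-E/u_0$ is smooth and close to $\kappa$. This proves (1).

The return time is the integral of $u^{-2}$ along the $Y$-orbit. By the Morse lemma with parameters, $u=u_0+s^2$ near the minimum, for a smooth coordinate $s$ along the orbit. Away from the minimum the integrand is smooth. A partition of unity gives (3).
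\end{proof}

\subsection{The normal form}

Write $z=(z_1,\dots,z_{d-1})$ with $z_i\in\R^2$, and put $\sigma_i=|z_i|^2/2$.

\begin{proposition}\label{prop:aa}
For every $r$ there is an arbitrarily $C^r$-small time-dependent Hamiltonian $w_1$, depending only on time and on $(a,z)$ and supported near $(a_0,0)$, with the following property. Let $\phi_1$ be its time-one map, with $h$ as a parameter. After an $h$-dependent canonical change of $(\theta,z)$ near $\cO$, commuting with the torus action, the map $\phi_1\circ\cP$ preserves $\lambda=(h,J,\sigma)$. It acts on
\[
x=\theta_1/2\pi,\qquad y=2\pi\big(L-H_1^{-1}(h)\big)
\]
as a singular twist map with $\gamma=3/2$.
\end{proposition}

\begin{proof}
Compose $S_a$ with a small rotation of each plane, cut off away from $(a_0,0)$, so that the rotation angles at $a_0$ and $2\pi$ become rationally independent. Call the result $S_a$ again. Its fixed point continues smoothly in $a$. For $a$ near $a_0$ there are no resonances up to a given finite order. Birkhoff's theorem therefore gives symplectic coordinates $z$, smooth in $a$, in which
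\[
S_a=N_a+O(|z|^{r+2}),
\]
where $N_a$ is the time-one map of a polynomial $b(a,\sigma)$. By (P1), $N_aS_a^{-1}$ is generated by a Hamiltonian which is $O(|z|^{r+3})$. Cut off at $|z|\sim\delta$, this Hamiltonian has $C^r$ norm $O(\delta^3)$. Let $w_1$ be the concatenation of the two Hamiltonians. Then $\phi_1\circ\cP$ acts on $z$ exactly by $N_a$ near $(a_0,0)$.

Lift the new coordinates $z$ by (P2). For $E<0$, both $\phi_1\circ\cP$ and the time-one map of $b$ are symplectic lifts of $N_a$. By (P2) again, $\phi_1\circ\cP$ adds $\partial_Ab(a,\sigma)+\Pi(a)$ to $\theta$, for some function $\Pi$. Evaluate at $z=0$ and use Lemma~\ref{lem:ret}(2). We find that $x$ advances by
\[
P(y,\lambda)=\frac{1}{2\pi}H_1'(L)\,\cT|_{z=0}+(\text{a function smooth across }y=0).
\]

Since $E=h-H_1(L)$, Lemma~\ref{lem:ret}(1) gives $u_0|_{z=0}=y\,k(y,\lambda)$ with $k$ smooth and positive. Regard $\varphi|_{z=0}$ as a function of $(s,y,\lambda)$. Replace $y$ by $\eta y$ and $s$ by $\sqrt\eta\,s$ in Lemma~\ref{lem:ret}(3):
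\[
\eta^{3/2}\cT=\int_\R\frac{\varphi(\sqrt\eta\,s,\eta y,\lambda)\,ds}{(y\,k(\eta y,\lambda)+s^2)^2}+O(\eta^{3/2}).
\]
For $y$ in a compact subset of $(0,\infty)$, each derivative of the integrand in $(y,\lambda)$ is $O((1+s^2)^{-2})$. By dominated convergence the right-hand side tends to $\frac\pi2\varphi(0,0,\lambda)\,(k(0,\lambda)y)^{-3/2}$ with all derivatives. This is \eqref{eq:twist}.
\end{proof}

\section{Oscillatory motions of positive measure}

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and let the three masses be arbitrary. The functions $W\in\cS$ for which the oscillatory solutions of $H+W$ fill a set of positive Lebesgue measure in $\R^{4d}$ are dense in $\cS$. In particular they accumulate at $W=0$.
\end{theorem}

\begin{proof}
Let $W_0\in\cS$. By Lemma~\ref{lem:av}, $(H+W_0)\circ\Phi=\bar H+\varrho$, where $\varrho$ is flat and $SO(d)$-invariant. Let $\chi(\xi,p)$ be an invariant cut-off, supported in $\cB\times\{|p|<1\}$, which equals $1$ when $p$ is small and $\xi$ is near a circular orbit of radius $1$. Define $W_1$ by
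\[
W_1\circ\Phi=-\chi(\xi,p)\,\zeta(Ru)\,\varrho .
\]
Since $\varrho$ is flat, $W_1\to0$ in $\cS$ as $R\to\infty$. Fix $R$ large. Then fix $j$ so large that the orbits in Lemma~\ref{lem:ret} stay where both cut-offs equal $1$. Along them $(H+W_0+W_1)\circ\Phi=\bar H$.

Take $w_1$ from Proposition~\ref{prop:aa}. Choose $y_*$ and a ball $\Lambda\subset\{\sigma_i>0\}$ inside the range where the normal form holds. Theorem~\ref{thm:twist} gives $g$ and $\Omega$. By (P1), $g$ is generated by a small time-dependent Hamiltonian in $(x,y,\lambda)$, supported in $|y|<y_*$. Multiply it by a fixed cut-off in $\lambda$ which equals $1$ on a smaller ball $\Lambda'$, and call the result $w_2$. The flow of $w_2$ preserves $\lambda$, and for $\lambda\in\Lambda'$ it acts on $(x,y)$ by $g$.

Apply (P3) to the concatenation of $w_1$ and $w_2$, in a short flow box just before $\Sigma$. The resulting perturbation of $\bar H$ commutes with $J$. It therefore extends to an $SO(d)$-invariant function, which we write as $W_2\circ\Phi$. The support of $W_2$ lies in a compact set which depends only on $j$, and $W_2$ is as small as we wish in any $C^r$ norm. Hence $W=W_0+W_1+W_2$ can be taken in any neighbourhood of $W_0$.

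For $\lambda\in\Lambda'$, the return map of $(H+W)\circ\Phi$ to $\Sigma$ preserves $\lambda$ and acts on $(x,y)$ by $g\circ T$. Consider a point of $\Sigma$ with $\lambda\in\Lambda'$ and $(x,y)\in\Omega_\lambda$. Its orbit returns to $\Sigma$ infinitely often in both directions, with return times bounded below. So it is defined for all time, and $|q_1|+|q|$ has finite lower limits. Between the $k$-th return and the next, $|q|$ reaches a value of order $1/y_k$, by Lemma~\ref{lem:ret}(1). The orbit is therefore oscillatory, and so is its image under $\Phi$.

By Fubini's theorem these points have positive measure in $\Sigma$. Their orbits have positive measure in $M_0$, and the rotations of these orbits have positive measure in $\R^{4d}$.
\end{proof}

\begin{remark}
The solutions obtained have negative energy and large angular momentum, and their binary stays nearly circular. The perturbation $W$ depends on the momenta and is not analytic. Its first part $W_1$ removes the exponentially small splitting of the parabolic manifolds computed in \cite{GMPS}.
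\end{remark}

\section{The Newtonian Sitnikov problem}

The Sitnikov problem with eccentricity $0<e<1$ is the equation
\[
\ddot z=-\frac{z}{(z^2+\rho^2)^{3/2}},\qquad \rho=\tfrac12(1-e\cos\upsilon),\quad t=\upsilon-e\sin\upsilon .
\]
For $e=0$ it is integrable and has no oscillatory motions. We record a zero of a non-trivial solution by the point $(t,v)$, $v=|\dot z|$, of the cylinder $\cC=\R/2\pi\Z\times(0,\infty)$. Let $D^+$ be the set of zeros followed by another zero, and $D^-$ the set of zeros preceded by one. Both sets are open and bounded. Let $f:D^+\to D^-$ be the map to the next zero and $\cT$ the time it takes. The map $f$ preserves $v\,dv\,dt$, and $t\mapsto-t$ conjugates it to $f^{-1}$. Dividing $z$ by $v$ shows that $f$ and $\cT$ are defined for small $v$ and extend smoothly to $v=0$.

Let $\cK^+$ and $\cK^-$ be the sets on which all forward, respectively all backward, iterates of $f$ are defined. By Poincar\'e recurrence they agree up to a null set. Oscillatory solutions belong to $\cK=\cK^+\cap\cK^-$. After a last zero a solution escapes. The escape is \emph{parabolic} if $\dot z\to0$, and \emph{hyperbolic} otherwise. Let $\cH^\pm\subset\cC$ be the set of points whose solution escapes hyperbolically as $t\to\pm\infty$, after any number of zeros. It is open and disjoint from $\cK^\pm$.

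\begin{theorem}\label{thm:sit}
Let $0<e<1$. Almost every point of $\cK$ at which $f$ has a non-zero Lyapunov exponent gives a bounded solution. In particular, the oscillatory motions with a non-zero Lyapunov exponent have Lebesgue measure zero.
\end{theorem}

\subsection{The return map near the parabolic curve}

Part (1) of the next lemma is classical, and so is part (3) for small $e$ \cite{Mo}.

\begin{lemma}\label{lem:sit}
\begin{enumerate}
\item $\partial D^+$ is a smooth simple closed curve around $\cC$, along which the escape is parabolic. The complement of $\overline{D^+}$ is connected, unbounded and contained in $\cH^+$.
\item The first and second derivatives of $f$ are bounded by a negative power of the distance to $\partial D^+$.
\item $\partial D^+$ meets $\cH^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a large $z_0$. For $z\ge z_0$ the attraction decreases with $z$. So if two solutions leave $z=z_0$ upwards at the same time, the difference of their velocities grows while both stay above $z_0$. Hence there is $v_+(t)$ such that the solution leaving at time $t$ with speed $v$ returns, escapes parabolically or escapes hyperbolically, according as $v<v_+$, $v=v_+$ or $v>v_+$. By McGehee's theorem \cite{McG} the parabolic solutions form a smooth graph near infinity, so $v_+$ is smooth. Flowing back to $z=0$ is a diffeomorphism onto an open subset of $\cC$, and it takes $\{v\ge v_+\}$ onto $\cC\setminus D^+$.

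(2) By Sturm comparison, an interval of time on which $0<z\le\zeta$ has length at most $\pi(1+\zeta)^{3/2}$. Consider a solution leaving $z_0$ with speed $v_+-\delta$. At its highest point the parabolic solution is above it and has speed at least $\delta$. A parabolic solution has $\dot z^2\le2/z$. So the height is at most $2/\delta^2$, and $\cT=O(\delta^{-3})$. Near $\partial D^+$, $\delta$ is comparable to the distance to $\partial D^+$. It remains to bound the derivatives by a power of $\cT$.

Let $s(t)$ be $1$ plus the time to the nearer end of the excursion. The Sturm bound gives $(1+z)^{-3}=O(s^{-2})$, so the variational equation reads $\ddot\eta=O(s^{-2})\eta$. The logarithmic derivative of $|\eta|/s+|\dot\eta|$ is then $O(1/s)$. Hence the transition matrix between any two times is bounded by a power of $\cT$. Variation of constants gives the same for second variations. The speed at both ends of a long excursion is bounded below, so these bounds pass to $f$.

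(3) Suppose not. By (1) and reversibility, $\partial D^+\subset\overline{D^-}$. Hence $D^+\subset D^-$, and $D^+=D^-$ by symmetry. A point of the common boundary with $t=\pi/2$ gives a solution with a single zero which is parabolic in both directions. Its energy $\frac12\dot z^2-(z^2+\rho^2)^{-1/2}$ tends to $0$ at both ends. Since $\rho\dot\rho=\frac e4\sin\upsilon$, this means
\begin{equation}\label{eq:mel}
\int_\R\frac{\sin\upsilon\,dt}{(z^2+\rho^2)^{3/2}}=0 .
\end{equation}
Integrating the force from infinity and using $0<\rho<1$, we get $(1+z^2)^{-1/2}\le\frac12\dot z^2\le1/|z|$. Equivalently,
\[
\sqrt{|z|/2}\le|dt/dz|\le(1+z^2)^{1/4}/\sqrt2 .
\]
By the upper bound and Jensen's inequality, $|z|$ reaches $1.8$ within time $1.8\cdot2.08^{1/4}/\sqrt2<\pi/2$ of the zero. So the part of \eqref{eq:mel} outside $[0,\pi]$ has absolute value at most
\[
\sqrt2\int_{1.8}^\infty(1+z^2)^{1/4}z^{-3}dz\le1.07\sqrt2\int_{1.8}^\infty z^{-5/2}dz<0.42 .
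\]

On $[0,\pi]$ the integrand is non-negative, and $\upsilon-\sin\upsilon\le t\le\upsilon$. For $\pi/2-\sqrt2/3\le t\le\pi/2$ this gives $1.09\le\upsilon\le2.31$, so $\sin\upsilon\ge0.73$ and $\rho^2\le0.71$. For $\pi/2\le t\le\pi/2+\sqrt2/3$ it gives $\pi/2\le\upsilon\le2.58$, so $\sin\upsilon\ge0.53$ and $\rho^2\le0.86$. By the lower bound on $|dt/dz|$, we have $|z|\le\zeta$ when $|t-\pi/2|=\frac{\sqrt2}3\zeta^{3/2}$. The part of \eqref{eq:mel} over $[0,\pi]$ is therefore at least
\[
0.73\,A(0.71)+0.53\,A(0.86),\qquad A(b)=\int_0^1\sqrt{\zeta/2}\;(\zeta^2+b)^{-3/2}d\zeta .
\]
Divide $[0,1]$ into four equal parts and replace the second factor by its minimum on each. This gives $A(0.71)>0.37$ and $A(0.86)>0.30$. The total exceeds $0.429$, which contradicts \eqref{eq:mel}.
\end{proof}

\begin{lemma}\label{lem:path}
There is $C$ such that every path in $\cC\setminus(\cH^+\cup\cH^-)$ starting at a point $w\in D^+$ stays in $D^+$ and satisfies $\cT\le\cT(w)+C$.
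\end{lemma}

\begin{proof}
The function $\cT$ is large exactly near $\partial D^+$. If $\cT$ is large, the excursion crosses $|z|=z_0$ at two times $t_{\rm out}<t_{\rm in}$. These times vary continuously, and $\cT-(t_{\rm in}-t_{\rm out})$ is bounded.

Let $t_*$ be the time at which the solution given by Lemma~\ref{lem:sit}(3) crosses $|z|=z_0$ on its way out. If $t_{\rm out}\equiv t_*\pmod{2\pi}$ and $\cT$ is large, the crossing speed is close to $v_+(t_*)$, so the point lies in the open set $\cH^-$. By reversibility, if $t_{\rm in}\equiv-t_*$ and $\cT$ is large, the point lies in $\cH^+$.

Thus there is $\cT_0$ such that, on any part of the path lying in $D^+\cap\{\cT\ge\cT_0\}$, both $t_{\rm out}$ and $t_{\rm in}$ vary by less than $2\pi$. On such a part $\cT$ varies by a bounded amount. Since $\cT\to\infty$ at $\partial D^+$, the lemma follows.
\end{proof}

\subsection{The proof of Theorem \ref{thm:sit}}

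We use Pesin theory for maps with singularities \cite[Parts I and II]{KS}, in the following form. Let $f$ be a $C^2$ diffeomorphism between open subsets of a compact surface with boundary, and let $\mu$ be a finite absolutely continuous invariant measure. Suppose that the first two derivatives of $f^{\pm1}$ are bounded by a negative power of the distance to the boundary of their domains. Suppose also that the $\delta$-neighbourhoods of these boundaries have measure $O(\delta)$. Then the set of points with one positive and one negative exponent is, up to a null set, a countable union of compact \emph{blocks}. On each block there are transverse local stable and unstable curves of uniform size, which vary continuously in $C^1$. Both families are absolutely continuous. In particular, a given set of zero area has zero length in the two curves through almost every point.

By Lemma~\ref{lem:sit} this applies to $f$, with $\mu$ the restriction of $v\,dv\,dt$ to $\cK$. As $f$ preserves $v\,dv\,dt$, the two exponents add up to zero almost everywhere.

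\step{Step 1 -- almost every point of a block is interior to $\cK^+$.}
A local stable curve lies in $\cK^+$, so it misses $\cH^+$. By absolute continuity, for almost every point of the block, almost all of its stable curve lies in $\cK^-$. The curve then misses the open set $\cH^-$. The same argument applies to unstable curves. So almost every point of the block is \emph{good}, in the sense that both its curves miss $\cH^+\cup\cH^-$.

Let $w$ be a good point which is a density point of the good points. There are good points arbitrarily close to $w$ in each of the four quadrants cut out by its two curves. The curves of two such points, in opposite quadrants, bound a closed rectangle $\mathcal R$ with $w$ in its interior. The boundary $\partial\mathcal R$ misses $\cH^+\cup\cH^-$ and meets $\cK^+$.

Suppose that $f^n$ is defined on $\mathcal R$. The boundary of the disc $f^n(\mathcal R)$ has the same two properties, so it lies in $D^+$ by Lemma~\ref{lem:path}. The set $\cC\setminus D^+$ is connected and unbounded and misses this boundary, so it misses the disc. Thus $f^{n+1}$ is defined on $\mathcal R$. By induction $\mathcal R\subset\cK^+$.

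\step{Step 2 -- recurrent interior points are bounded.}
The open set $\operatorname{int}\cK^+\cap\cH^-$ lies in the null set $\cK^+\setminus\cK^-$, so it is empty. By Lemma~\ref{lem:path}, $\cT$ is bounded on each connected component of $\operatorname{int}\cK^+$. The map $f$ sends components into components. A recurrent point of $\operatorname{int}\cK^+$ returns to its own component, so its forward orbit meets only finitely many of them. Hence $\cT$ is bounded along this orbit, and the solution is bounded in the future.

Almost every point of $\cK$ is recurrent. The two steps therefore give boundedness in the future for almost every point with a non-zero exponent. Boundedness in the past follows by reversibility. \qed

\begin{remark}
By Theorem~\ref{thm:sit}, the conjecture can fail in the Sitnikov problem only through orbits with zero exponents. The construction of Section~3 starts from a rectangle of periodic points and uses no hyperbolicity. To prove the conjecture in full one would have to show that nothing of this kind occurs for the Newtonian force.
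\end{remark}

\end{document}
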